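\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{convent}{Conventions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\K}{\mathcal K}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\bD}{\bar\Delta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\begin{document}
\title{On the manifold problem for $H$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite $H$-space, and indeed every finitely dominated one, is homotopy equivalent to a closed PL manifold. Nothing is assumed about the fundamental group or the associativity of the product.
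\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An $H$-space is a space with a continuous product that has a unit. The familiar compact examples are the compact Lie groups, together with $S^7$ and $\RP^7$, but many other finite complexes carry such a product.

All of them resemble manifolds. Browder showed that a finite $H$-space satisfies Poincar\'e duality, and Browder and Spanier showed that its Spivak fibration is trivial. The question of whether it has the homotopy type of a closed manifold goes back to the beginnings of surgery theory. In this paper we answer it for PL, and hence for topological, manifolds.

\begin{bigthm}\label{A}
Every connected, finitely dominated $H$-space is homotopy equivalent to a closed PL manifold.
\end{bigthm}

\begin{rmk}
The simply connected case follows from Browder's surgery theory \cite{B4}. Cappell and Weinberger \cite{CW} treated fundamental groups that are $p$-groups with $p$ odd, or are infinite with cyclic $2$-torsion. For loop spaces, Notbohm \cite{N} proved finiteness, and Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP} obtained a smooth parallelizable manifold. Their proofs use maximal tori of $p$-compact groups, which are not available without a classifying space.
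\end{rmk}

Our starting point is the multiplicativity of the Euler characteristic. Klein, Malkiewich and Ramzi \cite{KMR} proved it for finitely dominated spaces, using Swan's theorem that the finiteness obstruction over a finite group is torsion. The manifold problem concerns exactly this torsion information, in both $K$-theory and $L$-theory. For loop spaces it is controlled by multiplicativity, applied to fibrations with fiber a circle. We construct an algebraic substitute for these fibrations, and use it to determine the form of the surgery obstruction. Let $\kappa\in L_2(\Z)$ be the class of Arf invariant one.

\begin{bigthm}\label{B}
Let $X$ be a finitely dominated $H$-space with finite fundamental group $\pi$, of rank at least two and formal dimension $n$. Then $X$ is a finite Poincar\'e complex, and the surgery obstruction in $L^h_n(\Z\pi)$ of any degree one normal map from a framed manifold to $X$ is a sum of classes
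\[ [(S^1)^j\to B\pi]\cdot\kappa,\qquad j\le 2,\quad j\equiv n-2 \pmod 4. \]
\end{bigthm}

As a result, $X$ is homotopy equivalent to a smooth, stably parallelizable manifold if $n\equiv1$, or if $n\equiv3$ and $\pi$ has odd order, or if $n\equiv 0\pmod 4$ and the Sylow $2$-subgroup is cyclic or elementary abelian. We do not settle the smooth problem in the other cases, where Kervaire invariants in codimension at most two remain.

The proof has four steps. First we show that the cochain complex of the universal cover is, at each prime, a Koszul complex coming from a torus, plus a torsion part of a simple form. This uses the loop space theorem of Lin and Kane. Second, a circle in this torus gives a preferred finite structure on $X$. Third, we change the Poincar\'e structure into a product structure, one Koszul factor at a time. Fourth, we use Wall's calculation of $L$-groups to see that these changes do no harm.

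\begin{convent}
All $H$-spaces are connected. A Hopf algebra is a finite dimensional, connected, graded commutative $\F_p$-algebra with a counital coproduct that need not be coassociative. Its reduced coproduct is $\bD$. Complexes are cohomologically graded and all functors are derived. Tensor products carry the diagonal action, $\bar U=U\otimes\F_p$, and $\Z_p$ denotes the $p$-adic integers. All $L$-spectra are $4$-periodic, and $L$ without decoration is quadratic $L$-theory of free modules.
\end{convent}

\section{Preliminaries}

We begin with the facts about $H$-spaces that we need. If $X$ is a finitely dominated $H$-space, then $\pi=\pi_1X$ is abelian and acts trivially on the homology of every connected cover, and these covers are $H$-spaces. Multiplying loops splits $X$ as the product of a torus and a finitely dominated $H$-space with finite fundamental group. So from now on $\pi$ is finite.

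The ring $H^*(X;\Q)$ is exterior on $\ell$ odd generators, where $\ell$ is the \emph{rank}. Its top degree is $n$. For a prime $p$, let $E_a(X)$, $a\geq1$, be the mod $p$ cohomology Bockstein spectral sequence. Each page is a differential Hopf algebra. Odd classes square to zero for $a\ge2$, since $c^2=Sq^1Sq^{|c|-1}c$ when $p=2$.

\begin{thm}[Browder, Browder--Spanier]\label{browder}
\leavevmode
\begin{enumerate}
\item[(a)] $X$ and its covers satisfy Poincar\'e duality over $\Z$ in dimension $n$ \cite{B1}. If $X$ is finite, its Spivak fibration is trivial \cite{BS}.
\item[(b)] Every even indecomposable of $E_a(X)$ is represented by a cycle.
\item[(c)] If $\ell\le1$, then $X$ is equivalent to a point, $S^3$, $S^7$, $\RP^3$ or $\RP^7$ \cite{B3}.
\end{enumerate}
\end{thm}

Part (b) is dual to the theorem of \cite[\S6]{B1} that a nonzero even primitive boundary in homology has infinite implications.

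\begin{thm}[Lin, Kane]\label{linkane}
Let $X$ be simply connected. For $p$ odd, the even indecomposables of $H^*(X;\F_p)$ are spanned by classes $\beta\mathcal P^mx$ with $|x|=2m+1$ and $m\ge1$. For $p=2$ there are none.
\end{thm}

By \cite[Thm 1.1]{K1} this is equivalent to the absence of torsion in $H_*(\Omega X)$, proved in \cite{L1,L2,K2}.

We next turn to Hopf algebras, in the spirit of \cite{B2}. A Hopf algebra $F$ is free over any sub-Hopf algebra $F'$. This is \cite[4.4]{MM}, whose proof does not use coassociativity. Suppose $c\notin F'$ and $\bD c\in F'\otimes F'$, as happens when $c$ has least degree. Then $F'[c]$ is a sub-Hopf algebra with $F'$-basis $1,c,\dots,c^{h-1}$. Here $h=2$ if $p$ and $|c|$ are odd, and otherwise $h>1$ is a power of $p$. So the ratio of the Poincar\'e polynomials of $F$ and $F'$ is a product of factors
\[ 1+t^d\quad(d\text{ odd}),\qquad 1+t^d+\dots+t^{(p-1)d}\quad(d\text{ even}). \]
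The factorization is unique, by induction on $d$. We call the integers $d$ that occur the \emph{degrees} of $F$ over $F'$.

Call an integer \emph{special} if it is $2p^j$ or $2p^j-1$ for some $j\ge0$. Say that $F$ is \emph{good} over $F'$ if none of its even degrees over $F'$ is special. In that case,
\begin{equation}\label{star}
|c|\text{ even and special},\quad \bD c\in F'\otimes F'\quad\Longrightarrow\quad c\in F'.
\end{equation}
By Theorem \ref{linkane}, $H^*(X;\F_p)$ is good over $\F_p$ when $X$ is simply connected.

Let $(E,\beta)$ be a page $E_a(X)$, and let $Y\subset E$ be generated by primitive cycles of degree two. List generators of $E$ over $Y$ in order of degree, so that the even ones are cycles and the odd ones give a basis of the odd indecomposables $Q^{\odd}E$. Adjoin them to $Y$ one at a time, adjoining $\beta c$ and $c^2$ just before each odd generator $c$. Each step $E'\subset E''=E'[c]$ has $\bD c\in E'\otimes E'$ and $\beta c\in E'$, so it is an inclusion of differential Hopf algebras.

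\begin{lem}\label{series}
If $c$ is even, then $H(E'')$ is free over $H(E')$ on the same powers of $c$ as $E''$ is over $E'$, and $Q^{\odd}H(E'')=Q^{\odd}H(E')$.

If $c$ is odd, then $\gamma=[\beta c]\in H(E')$ is primitive. Let $h\ge1$ be least with $\gamma^h=0$, and write $(\beta c)^h=\beta e$ with $e\in E'$. Then $H(E'')$ is free over $H(E')/(\gamma)$ on $1$ and
\[ c_+=[c(\beta c)^{h-1}-e], \]
and $Q^{\odd}H(E'')=Q^{\odd}H(E')\oplus\F_pc_+$.
\end{lem}

\begin{proof}
An even $c$ is a cycle, which gives the first basis. For odd $c$, the element $\bD\beta c=\beta\bD c$ is a boundary in $E'\otimes E'$. So $\gamma$ is primitive, $H(E')$ is free over $\F_p[\gamma]/\gamma^h$, and the annihilator of $\gamma$ is $\gamma^{h-1}H(E')$. The long exact sequence of $E'\subset E'\oplus cE'$ gives the second basis. In both cases all new relations have even degree.
\end{proof}

Write $Y'$ and $Y''$ for the images of $Y$ in $H(E')$ and $H(E'')$.

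\begin{lem}\label{good}
If $E$ is good over $Y$, then each $H(E')$ is good over $Y'$. At an odd step, either $\gamma\in Y'$ and $Y''=Y'/(\gamma)$, or $|\gamma|$ is not special and $Y''=Y'$.
\end{lem}

\begin{proof}
An even step adds only degrees of $E$ over $Y$. Consider an odd step. If $\gamma\in Y'$, then $Y'/(\gamma)$ injects into $H(E')/(\gamma)$ by freeness, and the ratio of Poincar\'e polynomials gains one odd factor. Otherwise $|\gamma|$ is not special, by \eqref{star}. Then $Y'$ and $\F_p[\gamma]/\gamma^h$ have no degree in common, so the Hopf algebra they generate is their tensor product. By freeness $Y'$ injects into $H(E')/(\gamma)$, and no even degree is added.
\end{proof}

\begin{cor}\label{torsion}
\leavevmode
\begin{enumerate}
\item[(a)] $H^*(X;\Z)/\tors$ is an exterior algebra. The polynomial recording the lengths of the $p$-torsion of $H^*(X;\Z)$ is divisible by $(1+t)^{\ell-1}$.
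\item[(b)] If $X$ is simply connected, the $p$-torsion has exponent $p$. If moreover there is $2$-torsion, some rational generator has a degree that is $3$ mod $4$ and is not special for $p=2$.
\end{enumerate}
\end{cor}

\begin{proof}
The Poincar\'e polynomial of $E_\infty$ has only odd factors, so $E_\infty$ is exterior. By Lemma \ref{series} every page has $\ell$ odd generators, so its Poincar\'e polynomial $P_a$ is divisible by $(1+t)^\ell$. The summands $\Z/p^a$ are counted by $t(P_a-P_{a+1})/(1+t)$. This proves (a).

For (b), take $E=E_1$ and $Y=\F_p$. By Theorem \ref{linkane} we may arrange that every even element adjoined is a boundary in $E$. Then $E_2$ is generated by the $\ell$ classes $c_+$, so $E_2=E_\infty$. If there is torsion, some $\gamma$ is nonzero. Its degree is not special, and $|c_+|=h|\gamma|-1$ with $h>1$.
\end{proof}

\section{Transgression}

In this section we describe the equivariant cochains of a cover of $X$. Fix a prime $p$. Let $P$ be the $p$-primary quotient of $\pi$, let $X'\to X$ be the cover with group $P$, and let $A=C^*(X';\Z)$. This is a perfect $\Z P$-complex and an $E_\infty$-algebra. The $p$-adic cohomology of $X'$ is that of the universal cover $\tilde X$.

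Write $P=C_1\times\dots\times C_r$ with $C_i$ cyclic of order $m_i>1$, and embed it in $T=(S^1)^r$. Let $R=H^*(BT;\Z_p)=\Z_p[y_1,\dots,y_r]$. The $y_i$ pull back to primitive classes on $X$. Let $Y_a$ be the image of $R$ in $E_a=E_a(X)$. As $Y_a$ is primitively generated, the kernel of $R\to Y_a$ is generated by $p$ and by $p$-power powers of linear forms.

The vector space $H^2(P;\Z)/p$ is filtered both by order and by height in $Y_1$. Two filtrations have a common adapted basis, so we may choose the decomposition of $P$ to make
\[ Y_1=\F_p[y_1,\dots,y_r]/(y_1^{n_1},\dots,y_r^{n_r}),\qquad n_i\text{ a power of }p. \]

For $b\in H^{k+1}(BT;\Z)$, let $S(b)$ be the cone of $b\colon\Z[-k-1]\to\Z$. This is a complex with $T$-action, having the cohomology of a $k$-sphere. A null-homotopy of $b$ on $X$ extends the unit to a $P$-map $S(b)\to A$, and so gives a class in $H^k(X')$. Call such classes \emph{toral}. They form a group, the image of $H^{k+1}(BT,X)$.

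\begin{thm}\label{toral}
The exterior algebra $H^*(X';\Z)/\tors$ has a set of toral generators.
\end{thm}

\begin{lem}\label{allgood}
$E_a$ is good over $Y_a$ for all $a$.
\end{lem}

\begin{proof}
By Lemma \ref{good} it suffices to treat $a=1$. The fiber of $X\to BT$ is an $H$-space, equivalent to $T/P\times X'$. As $E_1$ is free over $Y_1$, its Eilenberg--Moore spectral sequence starts from the tensor product of $E_1\otimes_{Y_1}\F_p$ and an exterior algebra on $r$ odd classes in column $-1$. So it collapses. Hence the even degrees of $E_1$ over $Y_1$ are those of $H^*(\tilde X;\F_p)$ over $\F_p$.
\end{proof}

Let $J$ be the kernel of $R\to H=H^*(X;\Z_p)$, and let $\mathcal Y=R/J$.

\begin{lem}\label{pure}
$\mathcal Y$ is a direct summand of the $\Z_p$-module $H$, and $J$ is generated in special degrees.
\end{lem}

\begin{proof}
The kernel of $R\to E_a$ is $I_a=\{f: p^{a-1}f\in p^aH\}$. It contains the ideal $I_a'=\{f:p^{a-1}f\in p^a\mathcal Y\}$. In a given degree, $\mathcal Y$ is a summand if and only if $I_a=I'_a$ there for all $a$. We induct on the degree $d>0$. If $d$ is not special, we are done because $I_a$ has no generators in degree $d$.

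Suppose $d$ is special and $p^ac\in\mathcal Y$ with $c\in H^d$. By induction and the K\"unneth theorem, $\mathcal Y^+\otimes\mathcal Y^+$ is a summand of $H^*(X\times X;\Z_p)$ in degree $d$. So $p^a\bD c=p^ag$ for some $g\in\mathcal Y^+\otimes\mathcal Y^+$, and $\bD c=g$ in $E_{a+1}\otimes E_{a+1}$. By \eqref{star}, $c$ lies in $Y_{a+1}$. This says that $p^ac\in p^a\mathcal Y+p^{a+1}H$. Since $\mathcal Y^d$ is finite, iterating gives $p^ac\in p^a\mathcal Y$.

Finally, the ideals $I'_a/p$ are the graded pieces of $J$ for the $p$-adic filtration of $R$. They are generated in special degrees, hence so is $J$.
\end{proof}

Let $\K$ be the Koszul complex over $R$ on a minimal set $m_1y_1,\dots,m_ry_r$, $b_1,\dots,b_s$ of homogeneous generators of $J$. Since $C^*(BT)$ is formal as an $E_2$-algebra \cite[Thm 1.2]{F}, we may multiply null-homotopies of these generators to get an $R$-linear map $f\colon\K\to C^*(X;\Z_p)$. The Bockstein spectral sequence of $\K$ is also graded by exterior word length, which the differentials lower by one. By Lemma \ref{pure}, its part of length zero is $Y_a$.

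\begin{lem}\label{koszul}
We have $E_a(\K)=Y_a\otimes\bigwedge U_a$, where $U_a$ has dimension $s$, has word length one, and lies in special degrees. The map $U_a\to Q^{\odd}E_a$ induced by $f$ is injective.
\end{lem}

\begin{proof}
Identify $U_a$ with the part of length one modulo $Y_a^+$. There are then natural maps $U_{a+1}\to U_a$, and $U_1\subset J/\mathfrak mJ$ with $\mathfrak m=(p,y_1,\dots,y_r)$. Let $N_a$ be the kernel of $U_a\to Q^{\odd}E_a$.

The first statement holds for $a=1$, because the image of $J$ in $R/p$ is generated by a regular sequence of length $r$. Assuming it for $a$, we will prove it for $a+1$ and show that $N_{a+1}\cong N_a$. This suffices. Indeed, for large $a$ the space $U_a$ is spanned by integral cycles, which vanish in $J/\mathfrak mJ$ by minimality. So all $N_a$ are zero.

Choose a complement $U^\circ$ of $N_a$. Apply Lemma \ref{series} to $Y_a\subset E_a$, listing a basis of $f(U^\circ)$ first among the generators of each odd degree. At a stage $E'$, let $U'\subset U^\circ$ be the part already adjoined. We claim that
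\[ H(Y_a\otimes{\textstyle\bigwedge}U')=Y'\otimes{\textstyle\bigwedge}(u_+),\qquad f(u_+)=f(u)_+, \]
where $u$ runs through the basis of $U'$, and that for every other odd generator $c$, either $\gamma=0$ or $|\gamma|$ is not special.

If $c=f(u)$, then $\gamma=[\beta u]\in Y'$, and the computation of Lemma \ref{series} is the same on both sides. Let $c$ be another odd generator, and suppose $\gamma\in Y'$. Then $\gamma$ dies in $Y_{a+1}=Y_a/(\beta U_a)$, so it lies in the ideal generated by the $\beta u$ with $|u|\le|c|$. For each such $u$ we have $f(u)\in E'$, because $U^\circ$ was listed first and $f(N_a)$ is decomposable. So $\gamma=0$. With Lemma \ref{good}, this proves the claim.

Now let $u\in N_a$ have degree $k$, and take the stage $E'$ just before the generators of degree $k$. As $f(u)\in E'$, the class $\beta u$ vanishes in $Y'$. So we can subtract an element of $Y_a^+U'$ from $u$ to get a cycle $\hat u$. Consider the image of $f(\hat u)$ in $Q^kH(E')$. By the claim, a class $c_+$ that does not come from $U'$ has degree less than $k$ or not special. So this image is a combination of classes $f(u'_+)$ with $|u'|<k$. These $u'_+$ lie in $Y_a^+U'$, and after subtracting them $f(\hat u)$ is decomposable in $H(E')$.

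Therefore $E_a(\K)=(Y_a\otimes\bigwedge U^\circ)\otimes\bigwedge(\hat u)$ has homology $Y_{a+1}\otimes\bigwedge(u_+,\hat u)$, and the $\hat u$ form a basis of $N_{a+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toral}]
Let $Q(X)\subset Q(X')$ be the indecomposables of cohomology modulo torsion. Since $A$ is perfect, $H^n(X)\to H^n(X')$ is the norm map $\Z\to\Z$. So $Q(X)$ has index $|P|$. Classes pulled back from $X$ are toral, with $b=0$, so we may work $p$-adically.

Let $\Xi$ be the free module on the Koszul generators belonging to $b_1,\dots,b_s$. It maps to $Q(X')$ by toral classes. Let $\Xi_0$ be the homology of $\K$ in word length one, modulo torsion. By Lemma \ref{koszul} for large $a$, it is a direct summand of $Q(X)$.

Let $\K'$ be the Koszul complex on the $y_i$ and $b_j$, so that $H(\K')=\bigwedge\Xi$. The evident algebra map $\K\to\K'$ is a rational equivalence. It makes $\Xi_0$ a subgroup of finite index in $\Xi$, compatibly with $Q(X)\subset Q(X')$. The Koszul complex on the $b_j$ alone has bounded cohomology, and its top group is the top cohomology of both $\K$ and $\K'$. On this group $\K\to\K'$ is multiplication by $\prod m_i=|P|$. So $\bigwedge^s\Xi_0\subset|P|\bigwedge^s\Xi$, and $\Xi_0$ has index at least $|P|$.

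As $\Xi_0$ is a summand of $Q(X)$, the map $\Xi/\Xi_0\to Q(X')/Q(X)$ is injective. By counting, it is onto.
\end{proof}

Now choose toral generators $\xi_1,\dots,\xi_\ell$, of degrees $k_j\ge3$. Changing notation, let $b_j$ be the corresponding polynomials, and $f_j\colon S_j=S(b_j)\to A$ the corresponding maps. Put
\[ K=\bigotimes_{j\le\ell}S_j,\qquad V=\bigotimes_{j\le r}S_j,\qquad K_>=\bigotimes_{j>r}S_j. \]
Complexes of this kind were studied by Benson and Carlson \cite{BC}.

\begin{prop}\label{structure}
The generators can be chosen so that $b_j$ mod $p$ is a nonzero scalar multiple of $y_j^{n_j}$ for $j\le r$, and is zero for $j>r$. There is then a graded $\F_p$-vector space $W$ with trivial action, and a map $W\to A$, such that for $M=K_>\oplus W$ the following hold.
\begin{enumerate}
\item[(a)] The product map $V\otimes M\to A$ is the inclusion of a summand, whose complement has finite cohomology of order prime to $p$.
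\item[(b)] $H^*(P;\bar M)\to H^*(X;\F_p)$ is onto.
\item[(c)] $E_2$ is generated by $Y_2$ and odd classes.
\end{enumerate}
\end{prop}

\begin{proof}
The product map $K\to A$ is an isomorphism on cohomology modulo torsion. By Poincar\'e duality, $K\to A\simeq A^\vee[-n]\to K^\vee[-n]$ is an equivalence. So $K$ is a summand of $A$. Then $K^{hP}$, the Koszul complex on the $m_iy_i$ and $b_j$, is a summand of $C^*(X)$ containing the unit. So these elements generate $J$. Integral changes of basis among the $\xi_j$ of each degree, and subtraction from $b_j$ of multiples of polynomials $b_i$ of lower degree, give the stated form. In particular $V$ is perfect, and $\bar K_>$ has trivial action.

Let $A^t$ denote $A$ with trivial action. The shear $(u,v)\mapsto(u,uv)$ of $X'\times X'$ gives an equivalence $A\otimes A\to A\otimes A^t$. On cohomology with field coefficients it is the identity plus terms that lower the degree in the second factor. So it induces an equivalence $K\otimes A\simeq K\otimes A^t$. The $b_j$ act as zero on $A$, so $A$ is a summand of $K\otimes A$. By Corollary \ref{torsion}(b), $A\otimes\Z_p$ is therefore a summand of a sum of shifts of $K\otimes\Z_p$ and $\bar V$.

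The complex $\bar V$ is indecomposable over $\F_pP$, since $H^*(P;\bar V)$ is a cyclic module. It remains so over $\Z_pP$. For $\bar V\otimes\F_p=\bar V\oplus\bar V[1]$, so a nonzero proper summand would reduce to a shift of $\bar V$. But the reduction of a torsion complex has cohomology in its lowest degree and in the next, while $H^1(\bar V)=0$. By the Krull--Schmidt theorem, the $p$-primary part of the complement of $K$ is $V\otimes W$ for some $W$. Restricting along the unit of $V$ defines $W\to A$.

We now have two maps $V\otimes M\to A$ that agree on $M$, namely the inclusion just found and the product map. Since $\bar M$ has trivial action and $b_1,\dots,b_r$ is a regular sequence in $H^*(P;\F_p)$, the map $H^*(P;\bar M)\to H^*(P;V\otimes\bar M)$ is onto. So the two maps agree on mod $p$ hypercohomology, and the second is also an equivalence mod $p$. This gives (a) and (b).

Finally, $p$ annihilates $V\otimes W$, and $p$-adically $K^{hP}$ is the tensor product of $\K$ with an exterior algebra. By Lemma \ref{koszul}, $E_2$ has no even degrees over $Y_2$, which gives (c).
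\end{proof}

\section{Finite structures}

In this section we give $X$ a finite structure that is compatible with duality. The use of a circle follows \cite{N,BKNP}, but here the circle acts only on a chain complex. Recall that a finite Poincar\'e complex is \emph{weakly simple} if the Whitehead torsion of its duality lies in $SK_1(\Z\pi)$.

\begin{prop}\label{simple}
If $\ell\ge2$, then $X$ is homotopy equivalent to a weakly simple finite Poincar\'e complex. If $r\ge2$, then $[V]=0$ in $K_0(\Z P)$.
\end{prop}

\begin{proof}
We start with a general construction. Let $\Lambda$ be a commutative local ring and $\Gamma$ a connective $\Lambda$-algebra. Suppose $\Gamma$ is perfect over $\Lambda$ with Euler characteristic zero, and $\Lambda\to\pi_0\Gamma$ is onto. If $U$ is a perfect $\Gamma$-module with $[U]=0$, a path from $U$ to $0$ in $K(\Gamma)$ gives a generator $\theta(U)$ of $\det_\Lambda U$. It does not depend on the path, because $K_1(\Gamma)$ comes from units of $\Lambda$, and these act on $\Gamma$ with determinant one. So $\theta$ commutes with base change.

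As a first case, let $\Lambda$ be a field of characteristic zero, $\Gamma=C_*(S^1;\Lambda)$, and $U=\bigotimes_jS(\lambda_jy^{(k_j+1)/2})$ with $(\lambda_j)\ne0$. Suppose $\lambda_j\neq0$ for some $j\ne i$. Then $U$ is the cone of an even self-map of a perfect module, the product of the factors other than the $i$th. So $\theta(U)$ is the generator $\omega^i$ of $\det\bigwedge(\xi_1,\dots,\xi_\ell)$ that matches the monomials prime to $\xi_i$ with their products by $\xi_i$. Taking all $\lambda_j=1$ shows that $\omega^i$ does not depend on $i$. Hence $\theta(U)$ is a fixed generator $\omega_1$, equal up to sign to the monomial basis. It is also independent of the choice of generators, since an automorphism of the exterior algebra has graded determinant one when $\ell\geq 2$.

Now let $C=C^*(\tilde X;\Z)$. It is rationally acyclic at each character $\chi\ne1$ of $\pi$, so its determinant there has a canonical generator $\omega_\chi$. Together with $\omega_1$, these give a generator $\omega$ of $\det_{\Q\pi}(C\otimes\Q)$. We claim that $\omega$ generates $\det_{\Z\pi}C$. This can be checked at each prime $p$. There $C$ is $K\oplus(V\otimes W)$ over the factor $\Lambda=\Z_pP$ of $\Z_p\pi$, and zero over the other factors.

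If $P=1$, the claim follows from Corollary \ref{torsion}(a). Otherwise $V\otimes W$ is a sum of shifted cones of $p$ on $V$, each of torsion $p^{\chi(V)}=1$, so we need only consider $K$. Let $G\subset T$ be generated by $P$ and the first circle, and let $\Gamma=C_*(G;\Z_p)$. Since $H^*(BG;\bar K)$ is finite dimensional, $K\otimes\Z_p$ is a perfect $\Gamma$-module. At the trivial character we are in the case above. So $[K]=0$ in $K_0(\Gamma)=\Z$, and $\theta(K)$ specializes to $\omega_1$. At any other character $K$ becomes the zero module, so $\theta(K)$ specializes to $\omega_\chi$. This proves the claim.

As $\tilde K_0(\Z\pi)=\operatorname{Pic}(\Z\pi)$, the finiteness obstruction vanishes. Realizing a unit by a Whitehead torsion, we get a finite model whose cellular basis has determinant $\omega$. Its duality has determinant $\pm1$ at every character. A unit of finite order in $\Z\pi$ lies in $\pm\pi$ by Higman's theorem, so the model is weakly simple. The same determinant argument applies to $V$ when $r\ge2$.
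\end{proof}

\section{Cobordism}

In this section we simplify the Poincar\'e structure on $A$. We take $p=2$, and assume $r\ge2$ and $\ell\ge3$. Let $P_i=\prod_{j\ne i}C_j$.

For a $\Z P$-complex $U$, let $D_2U=(U\otimes U)_{h\Sigma_2}$ and $F(U)=\Hom(D_2U,\Z)$. An $n$-dimensional \emph{visible}, \emph{$i$-visible} or \emph{symmetric} form on $U$ is a class in $\pi_n$ of the first, second or third term of the sequence of norm maps
\[ F(U)_{hP}\to(F(U)^{hC_i})_{hP_i}\to F(U)^{hP}. \]
On finite free complexes, the first two define Weiss's visible $L$-spectra $L^v(\Z,P)$ and $L^v(\Z C_i,P_i)$. Any map $D_2U\to A$ gives a visible form, by evaluation on $[X]\in\pi_n(A^\vee)_{hP}$. The product of $A$ gives the visible signature of $X$.

\begin{thm}[Weiss]\label{weiss}
For a ring with involution $k$ and a group $G$, the assembly maps $BG_+\wedge L(k)\to L(kG)$ and $BG_+\wedge L^s(k)\to L^v(k,G)$ have the same cofiber.
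\end{thm}

Here $L^s$ is symmetric $L$-theory. See \cite{We}, and the lecture on assembly in \cite{Lu} for general coefficients.

Let $Z$ be the homotopy colimit of the $r$ assembly maps with common source
\[ BP_+\wedge L(\Z)\longrightarrow BP_{i+}\wedge L(\Z C_i). \]
It maps to $L(\Z P)$. By Theorem \ref{weiss}, the map $L_n(\Z P)\to\pi_n(L(\Z P)/Z)$ extends to a homomorphism $s$ on $L^v_n(\Z,P)$. It vanishes on closed manifolds, and on any class that is zero as an $i$-visible class for some $i$.

\begin{thm}\label{cobordism}
We have $s(X)=0$. Hence the image in $L_n(\Z P)$ of any surgery obstruction over $X$ comes from $\pi_nZ$.
\end{thm}

Write $A=U\oplus A_{\odd}$ with $U=V\otimes M$, as in Proposition \ref{structure}. The form on $U$ is nondegenerate, so we may take the sum to be orthogonal. Both summands are finite, since $[V]=0$.

\begin{lem}\label{oddpart}
$A_{\odd}$ is null-cobordant.
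\end{lem}

\begin{proof}
Here $2$ is invertible and $P$ acts trivially, so the form is the odd linking pairing of $X'$. If $n$ is even, the lower half of the cohomology is a Lagrangian. By Corollary \ref{torsion}(a), its length at each odd prime $q$ is even. So its projective class is a sum of even multiples of the classes $[\Z/q]$, and vanishes in the Tate cohomology of $\tilde K_0(\Z P)$.

If $n$ is odd, then so is $\ell$. The homotopy inverse $\iota$ of $X'$ has degree $-1$, and has eigenvalues $\pm1$ on mod $q$ cohomology. So the two summands of the middle torsion group on which $\iota-1$ and $\iota+1$ are nilpotent are both isotropic. This again gives a Lagrangian. Its alternating length is half that of $A_{\odd}$, which is zero by Corollary \ref{torsion}(a). So its projective class is zero.
\end{proof}

Call a complex \emph{elementary} if it is a sum of shifts of the trivial module $\F_2$. By Proposition \ref{structure}(b), any map from an elementary complex to $A$ factors through $M$. Elementary complexes are closed under tensoring with each other, with $S_j$ for $j>r$, and with $M$.

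Let $D_2^uS_j$ be the pushout of $D_2S_j\leftarrow D_2\Z\to\Z$. There is a cofiber sequence
\begin{equation}\label{d2}
S_j\to D_2^uS_j\to D_2(\Z[-k_j]),
\end{equation}
whose last term is elementary because $k_j$ is odd. The sequence splits mod $2$, since $\bar S_j$ is the cochain algebra of a representation sphere. Maps out of an elementary complex are annihilated by $2$, and hence detected mod $2$. So \eqref{d2} splits.

Choose a retraction, giving a product $D_2S_j\to S_j$. We have two maps
\[ a_j\colon D_2S_j\to D_2A\to A,\qquad a_j'\colon D_2S_j\to S_j\to A. \]
Both factor through $D_2^uS_j$, and they agree on $S_j$. So $a_j-a'_j$ factors through $D_2(\Z[-k_j])$. It records the Steenrod squares of $\xi_j$.

\begin{lem}\label{closed}
The map $D_2M\to D_2A\to A$ factors through $M$.
\end{lem}

\begin{proof}
By \eqref{d2}, on $D_2K_>$ it factors through the sum of $K_>$ and an elementary complex. The other summands of $D_2M$ are elementary, except for one shift of $\Z/4$ for each summand of $W$ that corresponds to an even class $v\in H^*(X;\F_2)$. There the map is the Pontryagin squar $\mathcal P(v)\in H^*(X;\Z/4)$.

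Now $v^2$ is a polynomial in the squares of generators. The squares of odd generators vanish in $E_2$. The even generators may be taken to be cycles, so their squares lie in $Y_2$ by Proposition \ref{structure}(c). Hence $\mathcal P(v)$ is the sum of a polynomial in the $y_i$, the integral Bockstein of a mod $2$ class, and twice a mod $2$ class. Each of these lifts to $M$.
\end{proof}

For $0\le i\le r$, let $\phi_i$ be the visible form on $U$ given by
\[ D_2U\to D_2S_1\otimes\dots\otimes D_2S_r\otimes D_2M\to A^{\otimes(r+1)}\to A, \]
using $a'_j$ for $j\le i$ and $a_j$ for $j>i$. So $\phi_0$ is the original form.

\begin{lem}\label{move}
Each $\phi_i$ is nondegenerate, and $\phi_{i-1}$ is $i$-visibly cobordant to $\phi_i$.
\end{lem}

\begin{proof}
Let $U_i\to U$ be obtained by omitting the factor $S_i$, and let $\partial$ be the composite $U\to U/U_i=U_i[-k_i]\to U[-k_i]$. The factorization of $a_i-a_i'$, multiplied by the map $D_2U\to A$ that defines $\phi_{i-1}$, gives a visible form $\psi$ on $U[-k_i]$ with
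\[ \phi_{i-1}=\phi_i+\partial^*\psi. \]

We claim that $\phi_i$ vanishes on $U_i$ as an $i$-visible form. Each of $a_j$ and $a'_j$ factors through the sum of $S_j$ and an elementary complex. With Lemma \ref{closed}, this shows that $D_2U_i\to A$ factors through $U_i$. So it is enough to prove $\pi_n((U_i^\vee)^{hC_i})_{hP_i}=0$.

For $j\ne i$ the class $y_j^{n_j}$ acts as zero on $\bar U_i$. So $(\bar U_i^\vee)^{hC_i}$ is a retract of its tensor product with the perfect $\F_2P_i$-complex $\bigotimes_{j\ne i}\bar S_j$. Its $P_i$-Tate construction therefore vanishes. So does that of $(U_i^\vee)^{hC_i}$, being annihilated by $|P_i|$. Our group is thus the group of maps $U_i\to\Z[-n]$. This is zero, since $U_i$ has cohomology only in degrees less than $n$.

Over any field, $H^*(U_i)$ is a subspace of $H^*(U)$ of half the dimension. So if $\phi_{i-1}$ is nondegenerate, it pairs $U_i$ perfectly with $U/U_i$. The form $\phi_i$ induces the same pairing, and so is nondegenerate too.

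It also follows that the adjoint $\partial^\dagger$ of $\partial$ factors through $U_i$. By the claim, we may do $i$-visible algebraic surgery on $\partial^\dagger$, whose source is finite. The result depends only on the restriction of the form to the fiber of $\partial$, and there $\phi_{i-1}$ and $\phi_i$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cobordism}]
It remains to show that $s(U,\phi_r)=0$. By Lemma \ref{closed}, $\phi_r$ is the product of a visible Poincar\'e structure on $V$ and an equivariant symmetric Poincar\'e structure on $M$. Note that
\begin{equation}\label{count}
\dim H^*(\bar M)=2^{\ell-r}+2\dim W
\end{equation}
is a power of $2$, because it divides $\dim H^*(X';\F_2)$.

Suppose $\ell>r$. Equivariant symmetric surgery on Postnikov truncations, and then on the middle torsion if the dimension is even, reduces $M$ to its middle intersection or linking form. The group $P$ acts trivially on this form. So the equivariant class of $M$ is determined by its signature and de Rham invariant. The signature of an exterior algebra is zero. In dimensions $1$ mod $4$, the de Rham invariant is $\dim W$ mod $2$. By \eqref{count} this can be odd only if $\ell=r+1$. But $k_1,\dots,k_r$ are special, so in that case Corollary \ref{torsion}(b) shows that the dimension $k_\ell$ of $M$ is $3$ mod $4$. Hence $M$ has an equivariant Lagrangian $M'$. Then $V\otimes M'$ is a Lagrangian for $\phi_r$, and it is finite since $[V]=0$.

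Suppose $\ell=r$. By \eqref{count}, $M=\Z$. So $E_1(\K)$ is generated over $Y_1$ in degree one, and $Y_2=Y_1/(y_i:m_i=2)$. Write $y_i^{n_i}=2c$ in $\mathcal Y$. Then
\[ \bD c=y_i^{n_i/2}\otimes y_i^{n_i/2}\quad\text{in }Y_2\otimes Y_2. \]
If $m_i>2$, this term is nonzero and occurs in the coproduct of no element of $Y_2$. Therefore all $m_i=2$, and $b_j=y_j^{n_j}$ in $H^*(P;\Z)$. So $S_j$ is the cochain complex of a representation sphere, and we may take the product chosen after \eqref{d2} to be its cup product. Then $\phi_r$ is the visible signature of the manifold $\prod\RP^{k_j}$.
\end{proof}

\section{Surgery}

In this section we find the torsion in the image of $\pi_nZ$, and deduce Theorems \ref{A} and \ref{B}. Here $P=C_1\times\dots\times C_r$ is any abelian $2$-group. Congruences on $n$ are mod $4$.

The projections of $P$ onto its subproducts split any functor $F(P)$ into summands $F(P)_I$, for $I\subset\{1,\dots,r\}$. The summand $F(P)_I$ depends only on $\prod_{i\in I}C_i$, and we call it \emph{mixed} if $|I|\ge2$. The spectrum $Z$ splits in the same way.

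Write $L'$ for weakly simple $L$-theory. We recall Wall's calculation from \cite[\S\S2.4, 3.3]{W}, see also \cite{HT}. Tate cohomology is taken with respect to the involution.

\begin{thm}[Wall]\label{wall}
\leavevmode
\begin{enumerate}
\item[(a)] For $\pi$ finite abelian, the kernel of the multisignature on $L'_n(\Z\pi)$ is the torsion subgroup. It is induced from the Sylow $2$-subgroup.
\item[(b)] For a cyclic $2$-group, the torsion is generated by $\kappa$ and $[S^1]\cdot\kappa$.
\item[(c)] For $|I|\ge2$, the map
\[ \tors\,L'_n(\Z P)_I\to L'_n(\Z_2P)_I=\hat H^{n+1}(K_1(\Z_2P)_I) \]
is injective if $n\not\equiv0$. If $n\equiv0$, its kernel is naturally the $I$-summand of the cokernel of the evaluation map
\[ \hat H^0(K_1(\Z_2P))\to\prod_{\chi\colon P\to\pm1}\Z_2^\times/\pm(\Z_2^\times)^2. \]
\end{enumerate}
\end{thm}

Let $L^U(kP)$ have as its decoration the subgroup generated by $SK_1$ and the $K_1(kC_i)$. It has the same mixed summands as $L'$, and $Z$ maps to $L^U(\Z P)$.

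\begin{lem}\label{detect}
Let $|I|\ge2$. For $n$ even, $L'_n(\Z_2P)_I=0$. For $n$ odd, $L'_n(\Z P)_I$ injects into $L^U_n(\F_2P)_I=\hat H^0(K_1(\F_2P)_I)$.
\end{lem}

\begin{proof}
Let $\mathfrak a\subset\Z_2P$ be the augmentation ideal, and let $\Phi$ be the linear map with $\Phi(g)=g^2$. The integral logarithm $(1-\frac12\Phi)\log\colon1+\mathfrak a\to\mathfrak a$ has kernel and cokernel $P$ \cite[Thm 6.6]{O}. So it identifies $K_1(\Z_2P)_I$ with $\mathfrak a_I$.

The involution permutes the basis $\{g-1\}$ of $\mathfrak a$. So $\hat H^1(\mathfrak a)=0$, and $\hat H^0(\mathfrak a)$ is spanned by the $g-1$ with $g^2=1$. Since $\log(1+2\mathfrak a)=2\mathfrak a$, the group $K_1(\F_2P)_I$ is the cokernel of the injective map $2-\Phi$ on $\mathfrak a_I$. This map is zero on $\hat H^0$, which gives the injection.
\end{proof}

The next lemma uses a transfer from a quadratic extension, an idea that appears in the study of closed manifolds in \cite{HMTW}.

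\begin{lem}\label{f4}
For $|I|\ge2$, the map $Z_I\to L^U(\F_2P)_I$ is null as a map of $L^s(\Z)$-modules.
\end{lem}

\begin{proof}
It factors through the analogue of $Z_I$ with coefficients $\F_2$. Give $\F_4$ its Galois involution. The transfer $L(\F_4)\to L(\F_2)$ sends $\langle1\rangle$ to the form of Arf invariant one, so it is an equivalence. By invariance under nilpotent ideals, so is $L(\F_4C_i)\to L(\F_2C_i)$. Our map therefore factors through $L^U(\F_4P)_I$. The homotopy groups of this spectrum are the Tate cohomology groups of $K_1(\F_4P)_I$. They vanish, since the units of augmentation one are filtered by $\F_4$-vector spaces with semilinear involution.
\end{proof}

These lemmas leave only $n\equiv0$, which we will reduce to elementary abelian groups. Assume until Proposition \ref{image} that all $m_i=2$. Then the Whitehead group of $P$ is zero. Localize at $2$, and write $L_I=L(\Z P)_I$ and $B=\Sigma^\infty\RP^\infty$.

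The usual ring maps $H\Z_{(2)}\to MSO$ and $H\F_2\to MO$ give compatible ring maps to $L^s(\Z)$ and $L^s(\F_2)$. Adjoining the periodicity class, all our spectra become modules over $\mathbb H=H\Z_{(2)}[u^{\pm1}]$ with $|u|=4$, see \cite{TW,HLN}. Such a module is the sum of its homotopy groups, and module maps are computed by the universal coefficient sequence. For instance $L_\emptyset=\mathbb H\oplus N$, where $\mathbb H$ is generated by the $E_8$ form and $N=\Sigma^2\mathbb H/2$ is generated by $\kappa$.

\begin{lem}\label{ooze}
Consider the assembly map $B\wedge L_I\to L_{I\cup\{l\}}$, where $l\notin I$.
\begin{enumerate}
\item[(a)] If $\alpha\colon\mathbb H\to L_I$ vanishes over $\Z_2$, then assembly is null on $B\wedge\mathbb H$.
\item[(b)] For $I=\emptyset$, assembly on $B\wedge N$ is an $\mathbb H/2$-linear map $\varphi\colon B\wedge N\to\Sigma N$ followed by a split injection.
\end{enumerate}
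\end{lem}

\begin{proof}
Let $g$ generate $C_l$, and let $k=\Z[\prod_{i\in I}C_i]$. The Rim square gives
\[ L(kC_l)\simeq L(k)\times_{L^U(k/2)}L(k) \]
by \cite[\S6.3]{R}. So the ring $L^s(\Z)\times_{L^s(\F_2)}L^s(\Z)$ acts, and reduced assembly is multiplication by a map
\[ B\to\mathcal J=\fib(L^s(\Z)\to L^s(\F_2)). \]
In degrees $0,1,2,3$ the homotopy groups of $L^s(\Z)$ are $\Z,\Z/2,0,0$, and those of $L^s(\F_2)$ are $\Z/2,0,\Z/2,0$. So $\pi_0\mathcal J$ is free on $1-g$, the group $\pi_1\mathcal J$ has order four, and $\pi_2\mathcal J=\pi_3\mathcal J=0$.

The group $\pi_1\mathcal J$ is detected by the de Rham invariant and the product with $\kappa$. Both are nonzero on each $\RP^{4j+1}$, since $H_{2j}(\RP^{4j+1};\Z^-)=\Z/2$ and $\chi(\RP^{4j})=1$. So $[\RP^{4j+1}]=u^j[S^1]$, and $[S^1]$ generates a summand of order two. The odd projective spaces generate the reduced oriented bordism of $\RP^\infty$ as a module, and $B\wedge\mathbb H$ is a sum of odd shifts of $\mathbb H/2$. It follows that $B\wedge\mathbb H\to\mathcal J$ factors through the summand $(\RP^2\wedge\mathbb H)\oplus\mathbb H$ generated by $[S^1]$ and $1-g$. Thus assembly has the form
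\[ a\circ\rho+(1-g)\circ\rho', \]
where $a$ is its restriction to $\RP^2$, $\rho\colon B\to\RP^2\wedge\mathbb H$, and $\rho'\colon B\to\mathbb H$. Note that $2\rho'=0$. Also, $1-g$ comes from the generator of $\fib(H\Z\to H\F_2)$.

In (a), $\alpha$ is null over $k/2$. So $(1-g)\alpha$ factors through $\fib(\mathbb H\to\mathbb H/2)\to\mathbb H$, which is multiplication by $2$, and the second term vanishes. By Theorem \ref{wall}(c) and Lemma \ref{detect}, we have $[S^1]\cdot\alpha=0$ and $\pi_2L_{I\cup\{l\}}=0$. (For $I=\emptyset$ use part (b) of that theorem.) So the first term vanishes too.

In (b), the map $N\to L(\F_2)$ is $\mathbb H/2$-linear, as both sides have even homotopy. So $1-g$ factors through the fiber of the identity of $N$, and is null. The spectrum $L_{\{l\}}$ has homotopy $\Z,0,0,\Z/2$, with the last group generated by $[S^1]\cdot\kappa$. So on $\RP^2\wedge N=\Sigma N\oplus\Sigma^2N$, the map $a$ is split injective on the first summand and null on the second.
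\end{proof}

\begin{lem}\label{triple}
For $|I|\ge3$, the map $Z_I\to L_I$ is zero on homotopy groups.
\end{lem}

\begin{proof}
The spectrum $Z_I$ is the colimit of the maps $B^{\wedge I}\wedge L_\emptyset\to B^{\wedge I\setminus i}\wedge L_{\{i\}}$ for $i\in I$. Let $\mathcal N_i$ be the kernel of the $i$th map on homotopy. Modulo the images of the targets, $\pi_*Z_I$ is the group of relations $\sum\tau_i=0$ with $\tau_i\in\mathcal N_i$.

By Lemma \ref{ooze}, $\mathcal N_i$ is the sum of $\pi_*(B^{\wedge I}\wedge\mathbb H)$ and the kernel of $\varphi$ applied to the $i$th factor of
\[ \pi_*(B^{\wedge I}\wedge N)=\tilde H_*(B;\F_2)^{\otimes I}[u^{\pm1}]\cdot\kappa. \]
Choose a basis of $\tilde H_*(B;\F_2)[u^{\pm1}]$ adapted to $\ker\varphi$. These kernels are then spanned by subsets of a single basis. So every relation is a sum of relations involving two indices only. Hence $\pi_*Z_I$ is generated by the images of the spectra $B^{\wedge I\setminus\{i,j\}}\wedge Z_{\{i,j\}}$.

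We next compute $L_{\{i,j\}}$. The group $\hat H^0(K_1(\Z_2P)_{\{i,j\}})$ has order two, and the unit $1+(1-g_i)(1-g_j)$ has character values $1,1,1,5$. So by Theorem \ref{wall}, the homotopy of $L_{\{i,j\}}$ is $\Z$ in degree $0$, zero in degree $2$, and at most $\Z/2$ in each odd degree. By Lemma \ref{detect}, the odd groups map by split injections to those of $L^U(\F_2P)_{\{i,j\}}$. By Lemma \ref{f4}, $Z_{\{i,j\}}\to L_{\{i,j\}}$ therefore factors through a map $\alpha\colon\mathbb H\to L_{\{i,j\}}$. This $\alpha$ vanishes over $\Z_2$, by Lemma \ref{detect}. Assembling with any third factor gives zero, by Lemma \ref{ooze}(a).
\end{proof}

\begin{prop}\label{image}
Let $P$ be any abelian $2$-group, and $|I|\ge2$. A torsion class in the image of $\pi_nZ_I\to L'_n(\Z P)_I$ is either zero, or has $|I|=2$ and $n\equiv0$ and equals $[S^1\times S^1]\cdot\kappa$.
\end{prop}

\begin{proof}
For $n\not\equiv0$ the class is zero by Theorem \ref{wall}(c) and Lemmas \ref{detect} and \ref{f4}. Let $n\equiv0$. The $I$-summand of the product in Theorem \ref{wall}(c) is $\Z/2$, and is the same for $P$ as for $P/2P$. The torsion of $L'_0(\Z P)_I$ is a quotient of it.

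Suppose $|I|\ge3$. A unit in $K_1(\Z_2[P/2P])_I$ is $1$ modulo $\prod_{i\in I}(1-g_i)$, so its character values are $1$ mod $8$. The torsion therefore injects into $L'_0(\Z[P/2P])_I$, and Lemma \ref{triple} applies.

Suppose $|I|=2$. If both factors have order two there is no torsion, as we just saw. Otherwise the group maps onto $\Z/2\times\Z/4$, where $[S^1\times S^1]\cdot\kappa$ is nonzero by the example of Morgan and Pardon (see \cite{TW,HMTW}). So this class generates the torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{simple}, we may take $X$ to be a weakly simple finite Poincar\'e complex. A normal map from a framed manifold then has an obstruction $\sigma\in L'_n(\Z\pi)$. The multisignature of a closed framed manifold is zero. So is that of $X$, since $\pi$ acts trivially on the exterior algebra $H^*(\tilde X;\Q)$. By Theorem \ref{wall}(a), $\sigma$ is torsion and is induced from its image $\sigma_P\in L'_n(\Z P)$.

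The summands of $\sigma_P$ with $|I|\le1$ have the required form, by Theorem \ref{wall}(b). Mixed summands occur only if $r\ge2$. If $\ell=r=2$, both generators have degree $3$ mod $4$, so $n\equiv2$ and the mixed summand is zero by Lemma \ref{detect}. Otherwise $\ell\ge3$, and by Theorem \ref{cobordism} the image of $\sigma_P$ in $L^h_n(\Z P)$ comes from a class in $\pi_nZ$. The image of this class in $L^U_n(\Z P)$ has zero multisignature, so Proposition \ref{image} describes its mixed summands.
\end{proof}

The obstruction is therefore zero in the cases listed after Theorem \ref{B}, and smooth surgery applies there.

\begin{proof}[Proof of Theorem \ref{A}]
After splitting off a torus, $\pi$ is finite. By Theorem \ref{browder}(c) we may assume $\ell\ge2$, so that $n\ge6$. By Proposition \ref{simple} and Theorem \ref{browder}(a), there is a degree one normal map from a framed manifold to $X$. We may take it to be an isomorphism on $\pi_1$.

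For each term $[(S^1)^j]\cdot\kappa$ of its obstruction, embed $(S^1)^j\times D^{n-j}$ in the source, representing the given map to $B\pi$. Replace the disk by a punctured PL Kervaire manifold. This adds the same term to the obstruction a second time. Since $\kappa$ has order two, the result is a PL normal map whose obstruction in $L^h_n(\Z\pi)$ is zero. Surgery turns it into a homotopy equivalence.
\end{proof}

\end{document}
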